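# Simple Loops on Surfaces and the Spacing of Their Lengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local statistics of the lengths of curve systems on a typical hyperbolic surface. For almost every closed hyperbolic surface of any genus, these lengths, rescaled to have mean spacing one, are distributed like a Poisson process. For almost every once-punctured torus the same holds for the lengths of the simple closed geodesics. In particular, the gaps are exponentially distributed. The proof uses the piecewise integral linear structure on Thurston's space of measured laminations.

Table of contents:

§1. Introduction
§2. The Length Function Near a Generic Lamination
§3. Stretch Vectors
§4. A Non-resonance Proposition
§5. Pairs of Nearby Curve Systems
§6. Proofs of the Theorems and Some Questions
References

## §1. Introduction

Let $\Sigma$ be a closed orientable surface of genus $g\ge2$ or the once-punctured torus. Its Teichmüller space $\mathcal T$ has dimension $d=6g-6$ or $d=2$. A *curve system* is the isotopy class of a disjoint union of essential non-peripheral simple loops, with parallel components allowed. Curve systems are the integral points of the space $\mathcal{ML}$ of measured laminations, for which Luo [Lu] found explicit piecewise integral linear equations. A point $X\in\mathcal T$ assigns a length $l_X(v)$ to each curve system $v$. This paper studies how these numbers are spaced.

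Let $l_1\le l_2\le\cdots$ be a sequence with $\#\{j:l_j\le L\}\sim cL^d$, and put $x_j=c\,l_j^d$. We call the sequence *Poissonian* if the random set $\{x_j-t\}$, with $t$ uniform in $[0,T]$, converges in distribution to the Poisson process of intensity one as $T\to\infty$. "Almost every" refers to the Lebesgue measure class.

**Theorem 1.** *For almost every $X\in\mathcal T$, the sequence of lengths of all curve systems on $X$ is Poissonian.*

**Theorem 2.** *For almost every once-punctured hyperbolic torus, the sequence of lengths of the simple closed geodesics is Poissonian.*

**Corollary.** *In both theorems, for every $s\ge0$,*
$$\lim_{N\to\infty}\frac1N\,\#\{j\le N: x_{j+1}-x_j>s\}=e^{-s}.$$

Some surfaces must be excluded, since isometries produce repeated lengths. We do not exhibit an individual surface that satisfies the conclusion. In genus at least two we do not obtain the statement for the connected curve systems alone.

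The growth of the number of simple closed geodesics was found by McShane and Rivin [MR] for the punctured torus and by Mirzakhani [Mi] in general. A power-saving error term is in [EMMo]. McShane and Parlier [MP] showed that simple lengths are generically distinct. These results do not describe the spectrum at the scale $L^{1-d}$ of the mean spacing. The Poisson law of Mirzakhani and Petri [MPe] concerns another limit, with bounded length and growing genus.

The theorems are analogues of the Berry–Tabor conjecture [BT], which predicts Poisson statistics for the values of a generic homogeneous function at lattice points. For quadratic forms, the pair correlation and finitely many higher correlations were computed in [Sa], [EMMz], [Va]. Sinai [Si] and Major [Ma] obtained the full Poisson law for random functions depending on infinitely many parameters. Here there are only $d$ parameters.

As in [Si] and [Ma], the Poisson law comes from superposing many independent sparse sets, but we have to prove the independence. On most thin cones in $\mathcal{ML}$ the function $l_X$ is linear to very high precision, so each cone contributes a quasi-periodic set of lengths. We show that the frequencies of different cones do not resonate. The geometric reason is that different laminations have different stretch lines.

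In §2 we linearize the length function, and in §3 we compare stretch vectors. The main step is the non-resonance statement of §4. Cones that are too close together for it to apply are treated in §5. The theorems are proved in §6.

## §2. The Length Function Near a Generic Lamination

The space $\mathcal{ML}$ is covered by the weight cones of finitely many standard train tracks, with disjoint interiors [PH]. Regard each cone as a subset of $\mathbf R^d$, so that its curve systems are its points in $\mathbf Z^d$. Write $|v|$ for the total weight and $\|v\|$ for the Euclidean norm. A *direction* is a point with $|v|=1$.

Call a direction $\lambda$ *generic* if it is interior to a cone, filling, uniquely ergodic, maximal when $\Sigma$ is closed, and satisfies
$$|a\cdot\lambda|\ge c_\lambda\|a\|^{-d}\qquad(0\ne a\in\mathbf Z^d)\tag1$$
for some $c_\lambda>0$. Almost every direction is generic. Unique ergodicity here is the theorem of Masur and Veech.

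The theorems are local in $X$, so we fix a small closed ball $B$ in a real analytic chart of $\mathcal T$. For the punctured torus, the flatness in the next lemma goes back to [MR]. The expansion in path weights follows Bonahon [Bo2].

**Lemma 2.1.** *The functions $X\mapsto l_X(v)$ extend holomorphically to a common complex neighborhood $U$ of $B$. For generic $\lambda$ there is a bounded holomorphic map $\xi_\lambda:U\to\mathbf C^d$, real on $B$, such that for every $A$ and all $v$ near $\lambda$,*
$$|l_X(v)-\xi_\lambda(X)\cdot v|\le C_A\|v-\lambda\|^A\qquad(X\in U).\tag2$$
*The bounds are uniform on a compact set of generic directions with a common constant in (1). For nearby $\lambda,\lambda'$ in such a set,*
$$\|\xi_\lambda-\xi_{\lambda'}\|\le C_A\|\lambda-\lambda'\|^A\quad\text{on }U.\tag3$$

*Proof.* Train paths lift to uniform quasi-geodesics. So the holonomy of $X$ defines a uniformly hyperbolic cocycle over the space of oriented bi-infinite train paths, and this persists on a complex neighborhood $U$. Let $\varphi_X$ be the logarithm of the squared multiplier on the expanding line. It is holomorphic in $X$, and its sum along a closed path is the length. Up to $O(e^{-cn})$ it depends only on the central $2n+1$ branches of a path. Hence
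$$l_X(v)=\tfrac12\sum_\gamma\varphi_X(\gamma)\,v(\gamma)+O(e^{-cn}|v|).\tag4$$
Here $\gamma$ runs over oriented paths of $2n+1$ branches, $\varphi_X(\gamma)$ is evaluated on any extension of $\gamma$, and $v(\gamma)$ is the measure of the leaves following $\gamma$. Letting $n\to\infty$ gives the holomorphic extension.

Lay the bands of $\gamma$ end to end. Then $v(\gamma)$ is the length of an intersection of $2n+1$ intervals, whose endpoints are integral linear forms in $v$ of norm $O(n)$. By (1), a nonzero integral form of norm $O(n)$ has constant sign on the ball of radius $c'n^{-d-1}$ about $\lambda$. On this ball the main term of (4) is therefore a linear function $\xi^{(n)}\cdot v$.

Comparing $n$ with $n+1$ gives $\|\xi^{(n+1)}-\xi^{(n)}\|\le Cn^{d+1}e^{-cn}$. The limit $\xi_\lambda$ satisfies (2), as one sees by taking $n$ comparable to $\|v-\lambda\|^{-1/(d+1)}$. For (3), apply (2) at both $\lambda$ and $\lambda'$ on the ball of radius $\|\lambda-\lambda'\|$ about $\lambda$. $\square$

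The proof also shows that laminations near $\lambda$ follow the same long paths as $\lambda$. Thus their supports converge to that of $\lambda$. Since $\xi_\lambda(X)$ is the derivative of $l_X$ at $\lambda$, it is defined and real analytic on all of $\mathcal T$.

## §3. Stretch Vectors

### 3.1. Known facts

Let $\lambda$ be generic. On the punctured torus, complete it by the two leaves running into the cusp. Let $F(X)$ be its horocyclic foliation on $X$, and let $I$ denote intersection number. We use the following results.

(a) The map $X\mapsto F(X)$ is a homeomorphism onto an open cone of measured foliations. The *stretch line* $X_s$, $s>0$, is defined by $F(X_s)=sF(X)$. In shear coordinates it is a ray through the origin. See [Th], [PT].

(b) For $\mu\in\mathcal{ML}$ one has $I(\mu,F(X))\le l_X(\mu)$, with equality exactly when $\mu$ is a multiple of $\lambda$. Also $l_{X_s}(\mu)/s\to I(\mu,F(X))$ as $s\to\infty$. See [Pa], [PT].

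(c) The function $s\mapsto l_{X_s}(\mu)$ is convex. See [BBFS] for finite-leaved laminations and [Te] in general.

(d) The differential $D\xi_\lambda$ is invertible at every point of $\mathcal T$.

For closed surfaces, (d) holds because $\xi_\lambda$ is Bonahon's shear coordinate, paired with weights by the non-degenerate Thurston form ([Bo1], [Bo2]). For the torus, take consecutive convergents $a,b$ of $\lambda$. By (2), $dl(a)\wedge dl(b)$ tends, up to sign, to $\det D\xi_\lambda$. The Poisson bracket of $l(a)$ and $l(b)$ is the cosine of their angle of intersection [Wo]. This tends to $\pm1$, which proves (d).

Define a nowhere vanishing analytic vector field $V_\lambda$ by
$$D\xi_\lambda(V_\lambda)=\xi_\lambda .$$
A lamination $\mu$ near $\lambda$ is carried by a thin neighborhood of $\lambda$ whose ties lie in $F(X)$. So $I(\mu,F(X))$ is linear in $\mu$ on a neighborhood of $\lambda$, which can be chosen uniformly for $X\in B$. By (b), this linear function is $\xi_\lambda(X)\cdot\mu$. Thus $V_\lambda$ is the velocity of the stretch line at $s=1$. The derivative of a convex function is at most its slope at infinity, so (b) and (c) give
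$$V_\lambda\, l(\mu)<l(\mu)\quad\text{if }\mu\notin\mathbf R\lambda,\qquad\qquad V_\lambda\, l(\mu)\le\xi_\lambda\cdot\mu\quad\text{if }\mu\text{ is near }\lambda.\tag5$$

From now on $K$ is a compact set of generic directions on which the constant in (1) and the neighborhood in (5) are uniform. Its complement can be given arbitrarily small measure. Constants may depend on $B$ and $K$.

### 3.2. Separation of stretch vectors

**Lemma 3.1.** *If $K',K''\subset K$ are disjoint compact sets, there are $C,\alpha>0$ such that for all $\lambda\in K'$, $\lambda'\in K''$ and $t>0$,*
$$\operatorname{vol}\{X\in B:\|V_\lambda\wedge V_{\lambda'}\|\le t\}\le Ct^\alpha.$$

*Proof.* By (3), the functions $V_\lambda\wedge V_{\lambda'}$ form a compact family of holomorphic functions near $B$. The bound is the usual Cartan estimate, provided none of them vanishes identically.

Otherwise $V_{\lambda'}=fV_\lambda$ on all of $\mathcal T$. If $f>0$ at a point, (5) gives both $f>1$ and $1/f>1$. So $f<0$ everywhere, and $l(\lambda')$ decreases along every stretch line of $\lambda$. By (b), $I(\lambda',F(X))=0$ for all $X$. This contradicts the openness in (a). $\square$

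For $\mu$ in the same cone as $\lambda$, put
$$G_X(\lambda,\mu)=l_X(\mu)-\xi_\lambda(X)\cdot\mu.$$
The function $l_X$ is convex on the cone [Mi, Appendix A]. Hence $G_X$ is non-negative and convex in $\mu$.

**Lemma 3.2.** *If $\lambda,\lambda'\in K$ are sufficiently close, then $\|V_\lambda\wedge V_{\lambda'}\|\ge c\,G_X(\lambda,\lambda')$ at every $X\in B$.*

*Proof.* Evaluate $d\log l(\lambda)$ and $d\log l(\lambda')$ on $V_\lambda$ and $V_{\lambda'}$. The diagonal entries of this matrix are $1$. Write the other two as $1-e$ and $1-e'$. By (5), we have $e\ge G_X(\lambda,\lambda')/l_X(\lambda')$ and $e'\ge0$. By continuity, $e\le1$. The determinant $1-(1-e)(1-e')$ is therefore at least $e$. $\square$

**Lemma 3.3.** *For $\lambda\in K$, $X\in B$ and small $t$, the directions $\mu$ with $G_X(\lambda,\mu)\le t$ have measure at most $C(\log 1/t)^{-1-1/d}$.*

*Proof.* Let $v,v'$ be curve systems in the cone with $|v|,|v'|\le h$ and $I(v,v')>0$. The system $v+v'$ is obtained from their geodesic representatives by resolving each crossing in the direction of the track. The resulting broken geodesics have a corner. By the collar lemma, its turning angle and its two adjacent edges are at least $e^{-Ch}$. Cutting the corner gives
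$$l_X(v)+l_X(v')-l_X(v+v')\ge e^{-C'h}.\tag6$$

Let $Q=\{\mu:|\mu|\le1,\ G_X(\lambda,\mu)\le t\}$. It is convex and contains $0$ and $\lambda$. Take $h=c\log(1/t)$ with $c$ small. For lattice points $v,v'\in hQ$, the left side of (6) is at most $2ht$. Hence all these lattice points are disjoint from one another. They have at most $d/2$ distinct components, so they lie in a hyperplane.

Contract $hQ$ by the factor $1/3$ toward a point of $hQ$ farthest from this hyperplane. The result contains no lattice point. Khinchin's flatness theorem says that such a convex body has bounded width for some nonzero integral form [KL]. So there is $0\ne a\in\mathbf Z^d$ with $|a\cdot\mu|\le C/h$ on $Q$. By (1), $\|a\|\ge ch^{1/d}$. Thus $Q$ lies in a slab of width $Ch^{-1-1/d}$. $\square$

## §4. A Non-resonance Proposition

Take $\lambda_1,\dots,\lambda_k\in K$, with repetitions allowed. Write $\xi_i,V_i$ for the associated maps, and put $p_i=\lambda_i/l_X(\lambda_i)$, so that $\xi_i\cdot p_i=1$. For $m=(m_1,\dots,m_k)\in(\mathbf R^d)^k$ define
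$$\omega_i=m_i\cdot p_i,\qquad \pi(m)=(m_i-\omega_i\xi_i)_i,\qquad \sigma(m)=\sum_i\omega_i,$$
$$g_X(m)=\big(L\,\pi(m),\ L^{1-d}(\omega_i)_i,\ L^{2-d}\sigma(m)\big).$$
In §6 the $\omega_i$ will be frequencies, and a resonance will be an integral vector made short by $g_X$.

**Proposition 4.1.** *For each $k$ there are $\kappa,\beta>0$ such that the following holds for all large $L$ and all $\lambda_1,\dots,\lambda_k\in K$. The points $X\in B$ satisfying both conditions below form a set of measure at most $L^{-\beta}$.*

*(i) $\|V_1\wedge V_i\|\ge L^{-\kappa}$ at $X$ for $i=2,\dots,k$.*

*(ii) There is $m\in(\mathbf Z^d)^k$ with $m_1\ne0$ and $\|g_X(m)\|\le L^\beta$.*

We begin with linear algebra. Let $W\subset(\mathbf R^d)^k$ be a subspace of dimension $j$, and set
$$Y_X=\{y\in\mathbf R^k:(y_i\xi_i(X))_i\in W\}.$$
This identifies $Y_X$ with the kernel of $\pi|_W$, and there $\sigma=\sum y_i$. Call points $X_0,X_1,\dots,X_d,X_*$ a *frame* if the following hold.

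- For each $i$, any $d$ of the vectors $\xi_i(X_1),\dots,\xi_i(X_d),\xi_i(X_*)$ form a basis, and so do $\xi_i(X_0),\xi_i(X_2),\dots,\xi_i(X_d)$.
- The vectors $\xi_i(X_0)$ and $\xi_i(X_1)$ are parallel for $i=1$ and for no other $i$.

**Lemma 4.2.** *(a) At some point of a frame, $\dim Y_X\le j/d$.*

*(b) Suppose that at every point of a frame $\dim Y_X\ge j/d$, and that $\sigma$ vanishes on $Y_X$ whenever equality holds. Then $m_1=0$ on $W$.*

*Proof.* Abbreviate $Y_{X_a}$ to $Y_a$. The kernels of $\pi$ at $X_1,\dots,X_d$ are independent. Hence $\sum_{a=1}^d\dim Y_a\le j$, which proves (a). In case (b), these dimensions all equal $j/d$, and $W$ is the direct sum of the corresponding subspaces.

Write
$$\xi_i(X_*)=\sum_a b_{ia}\xi_i(X_a),\qquad \xi_i(X_0)=\sum_a c_{ia}\xi_i(X_a),$$
and form the diagonal matrices $B_a=\operatorname{diag}_i(b_{ia})$ and $C_a=\operatorname{diag}_i(c_{ia})$. The direct sum decomposition gives $B_aY_*\subset Y_a$ and $C_aY_0\subset Y_a$. All $B_a$ are invertible, and so is $C_1$. By dimension, $B_aY_*=Y_a$ and $C_1Y_0=Y_1$. Therefore the diagonal matrix
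$$\sum_{a\ge2}\big(B_a^{-1}C_aC_1^{-1}B_1\big)^2$$
preserves $Y_*$. Its first entry is zero and its other entries are positive. The projection onto the first coordinate is a polynomial in it, and so also preserves $Y_*$. Since $\sigma$ vanishes on $Y_*$, we get $y_1=0$ on $Y_*$. Then $y_1=0$ on $Y_1,\dots,Y_d$, and $m_1=0$ on $W$. $\square$

We also need the theorem of Kleinbock and Margulis [KM, §3 and Theorem 5.2], in the following form.

*Let $h_X$ be injective linear maps from $\mathbf R^N$ to a Euclidean space, defined on the $3^N$-fold dilate of a ball $B'\subset\mathbf R^d$. Suppose that for every primitive sublattice $\Gamma\subset\mathbf Z^N$, the squared covolume of $h_X\Gamma$ is a polynomial in $X$ of degree at most $D$, with supremum at least $c$ on $B'$. Then $h_X\mathbf Z^N$ has a nonzero vector shorter than $t$ on at most a fraction $Ct^\alpha$ of $B'$. Here $C,\alpha>0$ depend only on $N,d,D,c$.*

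*Proof of Proposition 4.1.* Put $\rho=L^{-2\kappa}$, with $\kappa$ to be chosen. By the Vitali covering lemma, it suffices to bound the proportion of points satisfying (ii) in a ball $B'$ of radius $\rho$ whose center $X_1$ satisfies (i).

*Step 1. A frame in $B'$.* Obtain $X_0$ by flowing from $X_1$ along $V_1$ for time $c\rho$. Then $\xi_1(X_0)$ is parallel to $\xi_1(X_1)$. For $i\ge2$,
$$\xi_i(X_1)\wedge\xi_i(X_0)=c\rho\,D\xi_i(V_i)\wedge D\xi_i(V_1)+O(\rho^2),$$
which has norm at least $c'L^{-3\kappa}$. For bounded vectors $u_1,\dots,u_d$,
$$\det\big(\xi_i(X_1+\rho u_a)\big)_a=\rho^{d-1}\big(\det D\xi_i\cdot\det(V_i,u_2-u_1,\dots,u_d-u_1)+O(\rho)\big).$$
In each determinant required of a frame, at most one point has been chosen so far. The main terms are thus boundedly many polynomials in the remaining $u$'s, of bounded degree and with norms bounded above and below. We can choose $X_2,\dots,X_d,X_*\in B'$ making them all bounded away from zero. Let $\Theta$ be the product of the absolute values of these determinants and the norms of the wedges above. Then $\Theta\ge cL^{-C\kappa}$, where $C$ depends only on $k$ and $d$.

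*Step 2. Covolumes.* Let $\Gamma\subset\mathbf Z^{kd}$ be a primitive sublattice of rank $j$ and covolume $H$, with span $W$. Put $u=\lfloor j/d\rfloor$ and $a_X=\|\Lambda^{j-u}\pi|_W\|$. If $d\nmid j$, put $b_X=a_X$. If $d\mid j$, put
$$b_X=\|\Lambda^{j-u+1}\pi|_W\|+\|(\Lambda^{j-u}\pi\wedge\sigma)|_W\|.$$
Then $a_X=0$ says that $\dim Y_X>j/d$, and $b_X=0$ is the hypothesis of Lemma 4.2(b) at $X$.

We have
$$\|g_Xm\|^2\ge c\big(L^2\|\pi m\|^2+L^{2-2d}\|m\|^2+L^{4-2d}\sigma(m)^2\big).$$
Expand the Gram determinant of the right side on $W$ by the Cauchy–Binet formula. A minor using $j-r$ rows of $\pi$ and $r$ rows of the identity has weight $L^{j-dr}$. Replacing one identity row by $\sigma$ multiplies the weight by $L$. Hence
$$\operatorname{cov}(g_X\Gamma)\ge cH(a_X+Lb_X).\tag7$$

Now regard $W$ and the vectors $\xi_i,p_i$ at the $d+2$ points of the frame as variables. They range over a compact semialgebraic set, defined by norm bounds, by $\xi_i\cdot p_i=1$, and by $\xi_1(X_0)\wedge\xi_1(X_1)=0$. Lemma 4.2 uses only these data. So the Łojasiewicz inequality gives $E\ge1$, independent of $\kappa$, such that
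$$\max a_X\ge c\,\Theta^E,\qquad \max b_X\ge c\,\big(\Theta\,\|\mathrm{pr}_1|_W\|\big)^E.$$
The maxima are over the frame, and $\mathrm{pr}_1(m)=m_1$.

Suppose $\mathrm{pr}_1\Gamma\ne0$. Contracting the integral multivector of $\Gamma$ with a suitable coordinate of $m_1$ gives a nonzero integral multivector. Thus $\|\mathrm{pr}_1|_W\|\ge1/H$. By (7),
$$\sup_{B'}\operatorname{cov}(g_X\Gamma)\ge c\,\Theta^E\max(H,LH^{1-E})\ge c\,\Theta^EL^{1/E}\ge L^{1/(2E)},\tag8$$
once $\kappa$ is fixed small enough.

*Step 3. Passing to a quotient.* The least singular value of $g_X$ is at least $cL^{1-d}$. On any fixed dilate of $B'$ we may therefore replace $g_X$ by a Taylor polynomial of degree independent of $L$, changing all norms by at most a factor two. Do so, and let $M(\Gamma)=\sup_{B'}\operatorname{cov}(g_X\Gamma)$, with $M(0)=1$.

Put $R=L^{1/(4Ekd)}$, and choose a primitive sublattice $\Delta$ minimizing $M(\Delta)R^{-\operatorname{rank}\Delta}$. This is the usual Harder–Narasimhan device. Comparison with the zero lattice gives $M(\Delta)\le L^{1/(4E)}$. So $\mathrm{pr}_1\Delta=0$ by (8). On $\mathbf Z^{kd}/\Delta$ define
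$$h_X(m)=\frac{g_X\Delta\wedge g_Xm}{R\,M(\Delta)},$$
where $\Delta$ also denotes its multivector. If $\Gamma\supset\Delta$ and $\Gamma/\Delta$ has rank $r$, then
$$\operatorname{cov}\big(h_X(\Gamma/\Delta)\big)=\frac{\operatorname{cov}(g_X\Delta)^{r-1}\operatorname{cov}(g_X\Gamma)}{R^rM(\Delta)^r}.$$
For polynomials of bounded degree on a ball, the supremum of a product is comparable to the product of the suprema. So this covolume has supremum at least $cM(\Gamma)/(R^rM(\Delta))\ge c$.

By the Kleinbock–Margulis theorem, outside a fraction $CR^{-\alpha/2}$ of $B'$ we have $\|h_Xm\|\ge R^{-1/2}$ for all integral $m\notin\Delta$. At such points $\|g_Xm\|\ge R\|h_Xm\|\ge R^{1/2}$ whenever $m_1\ne0$. Any sufficiently small $\beta$ now works. $\square$

## §5. Pairs of Nearby Curve Systems

Choose disjoint compact sets $K_1,\dots,K_M\subset K$, each inside one cone and of diameter at most $\theta$. We call them *cells*. Here $\theta$ is small in terms of $K$.

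Let $L=2^n$ and $\delta=L^{-\varepsilon}$, with $\varepsilon>0$ small and fixed. Divide the directions into cubes of side $\delta$, and keep those that meet a cell. The cone $P_i$ over a retained cube is a *patch*. Choose in it a direction $\lambda_i$ belonging to its cell, and let $P_i'$ be the cone over the doubled cube. There are $O(\delta^{1-d})$ patches. By (2),
$$l_X(v)=\xi_i(X)\cdot v+O(L^{-d})\qquad(X\in U,\ v\in P_i',\ |v|\asymp L).\tag9$$

Call a pair $(i,j)$ of patches of the same cell *close at $X$* if $G_X(\lambda_i,\lambda_j)\le\delta$, and *far at $X$* otherwise. Patches at distance $O(\delta)$ are close, by (2).

Fix a constant $C_0$. Let $Z_n(X)$ be the number of quadruples $(i,j,v,v')$ such that $(i,j)$ is close at $X$, the points $v\in P_i'$ and $v'\in P_j'$ are distinct lattice points with lengths in $[L/2,3L]$, and
$$|l_X(v)-l_X(v')|\le C_0L^{1-d}.\tag{10}$$

**Proposition 5.1.** *For almost every $X\in B$, $Z_n(X)=o(L^d)$.*

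*Proof.* Let $s=\|\lambda_i-\lambda_j\|$. If (10) holds at some $X$, then $\|v-v'\|\le C(s+\delta)L$. Conversely, $s\le C(\delta+\|v-v'\|/L)$. So (3) and (9) give, on $U$,
$$l_X(v)-l_X(v')=\xi_i(X)\cdot(v-v')+O(\theta\|v-v'\|)+o(1).$$
By (d) and the Cauchy estimates, this function has gradient comparable to $\|v-v'\|$ near $B$, and second derivatives $O(\|v-v'\|)$. In a ball of radius $r$, condition (10) therefore holds on a fraction at most
$$\frac{CL^{1-d}}{r\,\|v-v'\|}.\tag{11}$$

First take pairs with $s\le C_1\delta$, for a large constant $C_1$. Sum (11) for the ball $B$ over the $O(L^d)$ points $v$ and over $0<\|v-v'\|\le C\delta L$. These pairs contribute $O(L^d\delta^{d-1})$ to $\int_BZ_n$.

For the other pairs, $\|v-v'\|\asymp sL$. Cover $B$ with bounded overlap by balls of radius $\delta$, and consider one with center $X'$. Fix $i$, $v$ and $j$. If (10) holds somewhere in this ball, then $|l_{X'}(v)-l_{X'}(v')|\le C\delta sL$. By (9), this leaves at most $C(\delta L)^{d-1}\cdot\delta sL$ points $v'$. By (11), the mean number of them satisfying (10) is at most $C\delta^{d-1}$.

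If $(i,j)$ is close somewhere in the ball, then $G_{X'}(\lambda_i,\cdot)\le C\delta$ on the whole cube of $P_j$. By Lemma 3.3 there are at most $Cn^{-1-1/d}\delta^{1-d}$ such $j$. Altogether,
$$\int_BL^{-d}Z_n\le Cn^{-1-1/d}.$$
This is summable in $n$, which proves the proposition. $\square$

## §6. Proofs of the Theorems and Some Questions

### 6.1. The proofs

In both theorems the asymptotic $\#\{j:l_j\le L\}\sim c(X)L^d$ is an elementary count of lattice points, or of primitive lattice points, in dilates of convex sets. So the mean number of points of $\{x_j-t\}$ in an interval tends to its length. By Kallenberg's criterion [Ka, Theorem 4.7], it suffices to prove
$$\operatorname{Prob}\big(\text{no }x_j\text{ lies in }t+J\big)\longrightarrow e^{-|J|}\tag{12}$$
for every finite union $J$ of bounded intervals with rational endpoints.

Fix $J$ and $\eta>0$. Choose $K$, then $\theta$, then the cells, so that the cells omit measure at most $\eta$ and each has measure at most $\eta$.

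For Theorem 1 let $\mathcal A=\mathbf Z^d$ and $q=1$. For Theorem 2 let $q$ be the product of the primes up to $1/\eta$, and let $\mathcal A$ consist of the vectors divisible by none of them. This set is $q$-periodic and differs from the set of primitive vectors by density $O(\eta)$. In either case, counting only the points of $\mathcal A$ that lie in patches changes the probability in (12) by $O(\eta)+o(1)$. The implied constant depends only on $B$ and $J$.

**Smoothing.** Write $t=c(X)r^d$. Let $N_i(r)$ be the number of $v\in\mathcal A\cap P_i$ with $c(X)l_X(v)^d\in t+J$. Fix $r_0\in[L,2L]$, and let $\mathbf E$ denote the average over $r\in[r_0,r_0+\delta^3L]$ against a rescaled copy of a fixed smooth probability density. All estimates below are uniform in $r_0$.

Write $v=y+(\xi_i\cdot v)p_i$ with $y\in\ker\xi_i$. By (9), the set counted by $N_i(r)$ is described, up to thin boundary layers, by two conditions:

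- $y$ lies in a fixed convex body of diameter and inradius comparable to $\delta L$;
- $\xi_i\cdot v-r$ lies in $J/(c(X)\,d\,r_0^{d-1})$.

Choose smooth majorants and minorants $f_1^\pm,f_2^\pm$ of these conditions, with values in $[0,1]$ and transition widths $\delta^2L$ and $\delta L^{1-d}$. Then
$$N_i^-\le N_i\le N_i^+,\qquad N_i^\pm(r)=\sum_{v\in\mathcal A}f_1^\pm(y)\,f_2^\pm(\xi_i\cdot v-r).$$
Poisson summation gives
$$N_i^\pm(r)=\sum_{m\in q^{-1}\mathbf Z^d}c_m^\pm\exp(2\pi\sqrt{-1}\,r\omega),\qquad\omega=m\cdot p_i.$$
Up to an error $O(L^{-A})$ for every $A$, we may keep only the terms with
$$\|m-\omega\xi_i\|\le\delta^{-3}L^{-1},\qquad|\omega|\le\delta^{-3}L^{d-1}.\tag{13}$$
Their number and size are polynomially bounded in $L$.

Let $\nu_i^\pm$ be the constant term. The sum of the $\nu_i^\pm$ over the patches of the cell $K_a$ tends to
$$w_a=|J|\,\operatorname{dens}(\mathcal A)\,\operatorname{vol}\{v\in\mathbf R_+K_a:l_X(v)\le1\}/c(X).$$
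Thus $\sum w_a=|J|+O(\eta)$ and $\max w_a=O(\eta)$.

**Lemma 6.1.** *If $\varepsilon$ is small enough, the following holds for almost every $X\in B$ and all large $n$. Let $i_1,\dots,i_k$ be patches, with $k\le M+1$. Suppose that for every $j\ge2$, either $i_1$ and $i_j$ belong to different cells, or $(i_1,i_j)$ is far at $X$. Then for every $A$ and any choice of signs,*
$$\mathbf E\big(N_{i_1}^\pm N_{i_2}^\pm\cdots N_{i_k}^\pm\big)=\nu_{i_1}^\pm\,\mathbf E\big(N_{i_2}^\pm\cdots N_{i_k}^\pm\big)+O(L^{-A}).$$

*Proof.* Condition (i) of Proposition 4.1 holds for far pairs by Lemma 3.2, provided $\varepsilon<\kappa$. For patches in different cells it holds outside a set of measure $CL^{-\kappa\alpha}$, by Lemma 3.1. There are $O(L^{\varepsilon d(M+1)})$ tuples. So for small $\varepsilon$, all exceptional sets together have measure at most a negative power of $L=2^n$. By the Borel–Cantelli lemma, almost every $X$ eventually avoids them.

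Expand the product, and consider a term satisfying (13) with $m_1\ne0$. If its frequency had $|\sum\omega_j|\le1$, then $\|g_X(qm)\|\le C\delta^{-3}\le L^\beta$, which has been excluded. So its frequency exceeds $1$ in absolute value, and its average is smaller than every power of $L$. The terms with $m_1=0$ give the right side. $\square$

**Two points in one cell.** Let $S_a$ and $S_a^\pm$ be the sums of $N_i$ and $N_i^\pm$ over the patches of $K_a$. Put
$$\Pi_a=(S_a^+)^2-S_a^-\ \ge\ S_a(S_a-1)\ \ge\ 0.$$
Split the square into three parts.

By Lemma 6.1, far pairs of patches contribute at most $w_a^2+o(1)$ to $\mathbf E\Pi_a$.

Next take the terms in which a lattice point is paired with itself, together with $-S_a^-$. A point has weights $z^-\le z^+$ in $S_a^\mp$, with $z^-\le1$ and $z^+$ bounded. So $(z^+)^2-z^-\le C(z^+-z^-)$, and these terms contribute at most $C\,\mathbf E(S_a^+-S_a^-)=o(1)$.

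The rest comes from distinct points in close patches. Its mean over $r_0\in[L,2L]$ is at most $CL^{-d}Z_n(X)$, which tends to zero by Proposition 5.1. Hence the mean over $r_0$ of $\sum_a\mathbf E\Pi_a$ is $O(\eta)+o(1)$.

**Inclusion–exclusion.** Let $\mathcal I\subset\{1,\dots,M\}$ and $b\notin\mathcal I$. Apply Lemma 6.1 repeatedly, each time removing a factor that is alone in its cell. With the bounds $S_a^-\le S_a\le S_a^+$ this gives
$$\mathbf E\prod_{a\in\mathcal I}S_a=\prod_{a\in\mathcal I}w_a+o(1),\qquad
\mathbf E\Big(S_b(S_b-1)\prod_{a\in\mathcal I}S_a\Big)\le\Big(\prod_{a\in\mathcal I}w_a+o(1)\Big)\mathbf E\Pi_b+o(1).$$
Put $S_a'=\min(S_a,1)$. Then
$$0\le\prod_{a\in\mathcal I}S_a-\prod_{a\in\mathcal I}S_a'\le\sum_{b\in\mathcal I}S_b(S_b-1)\prod_{a\in\mathcal I-\{b\}}S_a.$$
The indicator that all $S_a$ vanish is $\prod_a(1-S_a')$. Expanding it, we obtain
$$\Big|\,\mathbf E\prod_a(1-S_a')-\prod_a(1-w_a)\Big|\le\big(e^{\sum w_a}+o(1)\big)\sum_a\mathbf E\Pi_a+o(1).$$
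Also $\prod(1-w_a)=e^{-|J|}+O(\eta)$.

Integrate over $r_0$ with the slowly varying weight $r_0^{d-1}$, and sum over the dyadic ranges. The error terms are non-negative, so the last, incomplete range is controlled by the complete one. This proves (12) up to $O(\eta)$ for almost every $X\in B$. Letting $\eta\to0$ along a sequence, and using countably many $J$ and $B$, proves Theorems 1 and 2. $\square$

*Proof of the Corollary.* Taking $J=[0,s]$ in (12) gives
$$\frac1N\sum_{j\le N}(x_{j+1}-x_j-s)^+\longrightarrow e^{-s}.$$
The functions on the left are convex in $s$ and the limit is differentiable. So their right derivatives converge for $s>0$, which is the assertion. The case $s=0$ follows by monotonicity. $\square$

### 6.2. Some questions

**Question 1.** Does Theorem 2 hold on closed surfaces? On the torus, connectedness is approximated by congruence conditions. In higher genus we have no substitute to which Poisson summation applies.

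**Question 2.** Are the logarithms of the Markov numbers Poissonian? This is the case of the modular torus, after dividing by its isometries. See [Ri] for recent work on the counting function.
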